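\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\WW}{\mathcal W}
\newcommand{\CC}{\mathcal C}
\newcommand{\sa}{\mathsf a}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
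\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}
\newcommand{\tp}{{\mathsf t}}

\title[The threefold way in representations of compact groups]{The Local Semicircle Law and the Threefold Way in Representations of Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be an irreducible representation of a compact group, of large dimension $D$, and let $H$ be the sum of $\pi(\gamma)+\pi(\gamma)^{-1}$ over $(\log D)^C$ independent Haar distributed elements $\gamma$. For connected Lie groups, we prove the local semicircle law on the optimal scale, and we show that the level spacings of $H$ follow the GOE, GUE or GSE law according as $\pi$ is real, complex or quaternionic. For $SU(2)$ this is the prediction of Gamburd, Jakobson and Sarnak, with a polylogarithmic instead of a fixed number of generators. The same results hold for every compact group, in particular for random Cayley graphs of finite groups, after a vanishing Gaussian perturbation of the coefficients of the generators.
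\end{abstract}

\maketitle

\section{Introduction and main results}

Let $H$ be a hermitian random matrix with eigenvalues $\la_1\le\dots\le\la_D$. The number of eigenvalues within distance $\eta$ of an energy $E$ is measured by the Stieltjes transform
\[
m(z)=\frac1D\sum_{a=1}^D\frac1{\la_a-z},\qquad z=E+i\eta .
\]
For Wigner matrices, $m$ is close to the Stieltjes transform $m_{sc}$ of the semicircle law $\rho_{sc}(x)=(2\pi)^{-1}\sqrt{(4-x^2)_+}$, which solves $m_{sc}^2+zm_{sc}+1=0$. Building on \cite{ESY,EYY}, Cacciapuoti, Maltsev and Schlein \cite{CMS} proved that
\begin{equation}\label{eq:CMS}
|m(E+i\eta)-m_{sc}(E+i\eta)|\lesssim\frac1{D\eta}
\end{equation}
inside the spectrum, without logarithmic factors and down to the level spacing $\eta\simeq1/D$. Local laws are the first step in the proofs of universality of local eigenvalue statistics.

Wigner's matrices were meant as a model for operators whose entries are far from independent. For a typical complicated operator, the local statistics should depend only on whether the operator is real, complex or quaternionic; this is Dyson's threefold way \cite{Dy}. One would therefore like to know how little randomness suffices for \eqref{eq:CMS} and for universality. Bulk universality has recently been established for very sparse models, such as regular graphs of fixed degree \cite{OAI,HHW} and weakly disordered Anderson models \cite{YY}. These models still involve at least of order $D$ random variables. When the number of random parameters is a power of $\log D$, the local laws known to us stop at scales which are negative powers of $\log D$; see \cite{BBH,BvH} for general sums of independent matrices and \cite{BC} for the Sachdev--Ye--Kitaev model.

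A basic example with few parameters was proposed by Gamburd, Jakobson and Sarnak \cite{GJS}. Take generic rotations $\gamma_1,\dots,\gamma_J\in SU(2)$, and let $\sum_i(\gamma_i+\gamma_i^{-1})$ act in the representation of spin $\ell$. For integer $\ell$, this is an averaging operator on spherical harmonics. On the basis of numerical experiments, they predicted that as $\ell\to\infty$ the level spacings follow the GOE law for integer $\ell$ and the GSE law for half-integer $\ell$. The same question can be asked for any compact group. For a finite group, the operators in question are the irreducible blocks of the adjacency matrix of a random Cayley graph. (The whole graph superposes many blocks, and its spacings appear to be Poissonian \cite{LR}.) By the theorem of Alon and Roichman \cite{AR}, in the form given in \cite{LaRu}, of order $\log D$ random generators produce a spectral gap in a block of dimension $D$.

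We show that $(\log D)^C$ random generators already produce the local statistics of the threefold way, uniformly in the group and in the representation. We do not reach the case of fixed $J$ considered in \cite{GJS}, and for finite groups we need slightly random coefficients.

\medskip

We now define the models. Let $\Gamma$ be a compact group and $\pi$ an irreducible orthogonal representation on a real Hilbert space $\HH$. The commutant $\F$ of $\pi$ is $\mathbb R$, $\mathbb C$ or $\mathbb H$. We write $\beta=\dim\F\in\{1,2,4\}$ and $\dim\HH=\beta D$. In complex language, the three cases are the irreducible representations with Frobenius--Schur indicator $1,0,-1$, of dimension $D,D,2D$. Set $L=\log D$. For independent Haar distributed $\gamma_1,\dots,\gamma_J\in\Gamma$, let
\begin{equation}\label{eq:H}
H=\frac1{\sqrt{2J}}\sum_{i=1}^Jw_i\left(\pi(\gamma_i)+\pi(\gamma_i)^{-1}\right)
\end{equation}
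in one of the following two situations.
\begin{itemize}
\item[(A)] $\Gamma$ is a connected Lie group and $w_i=1$.
\item[(B)] $\Gamma$ is arbitrary, and the $w_i$ are independent Gaussian variables, independent of the $\gamma_i$, with mean $\sqrt{1-\sigma^2}$ and variance $\sigma^2$, where $1/L\le\sigma\le1$.
\end{itemize}
Since $H$ commutes with $\F$, its spectrum consists of $D$ numbers $\la_1\le\dots\le\la_D$, each repeated $\beta$ times. We assume that
\begin{equation}\label{eq:J}
L^{C_*}\le J\le D^{1/2}
\end{equation}
for a sufficiently large absolute constant $C_*$. On the smallest scales we average the energy over a window of width $D^{-1/2}$. We write $\hat E=E+D^{-1/2}\zeta$, with an independent standard Gaussian $\zeta$.

\begin{theorem}\label{t:law}
Assume (A) or (B), and \eqref{eq:J}. Fix $\kappa>0$ and $q\in\mathbb N$. There are constants $D_0,C_q$, depending only on $\kappa$ and $q$, such that the following holds for $D\ge D_0$.
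\begin{itemize}
\item[i)] With probability at least $1-e^{-L^3}$, we have $|m(E+i\eta)-m_{sc}(E+i\eta)|\le1/L$ for all $|E|\le2-\kappa$ and $L^{C_*}/D\le\eta\le1$.
\item[ii)] For all $|E|\le2-\kappa$, $1/D\le\eta\le1$ and $K>0$,
\[
\P\left(|m(\hat E+i\eta)-m_{sc}(E+i\eta)|\ge K\Big(\frac1{D\eta}+\frac1L\Big)\right)\le\frac{C_q}{K^q}\,.
\]
\end{itemize}
\end{theorem}

In the next two theorems we consider any sequence of models (A) or (B) satisfying \eqref{eq:J}, with $\beta$ fixed and $D\to\infty$. The group may change along the sequence. We denote by $\mathrm{Sine}_\beta$ the bulk limit, with intensity one, of the GOE, GUE or GSE, and by $p_\beta$ its spacing distribution.

\begin{theorem}\label{t:sine}
For every $E\in(-2,2)$, the point process $\{D\rho_{sc}(E)(\la_a-\hat E)\}_a$ converges in law, for the vague topology, to $\mathrm{Sine}_\beta$.
\end{theorem}

{\it Remark:} In model (B) with $E\ne0$ one can replace $\hat E$ by $E$. Indeed, multiplying all weights by $1+O(D^{-1/2})$ changes their joint law by $O(L\sqrt{J/D})$ in total variation.

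\medskip

As an application we obtain the spacing distribution of a single typical matrix.

\begin{theorem}\label{t:spacing}
The empirical distribution of the numbers $D\rho_{sc}(\la_a)(\la_{a+1}-\la_a)$, $1\le a<D$, converges weakly, in probability, to $p_\beta$.
\end{theorem}

{\it Remark:} The representation of $SU(2)$ of spin $\ell$ is real for integer $\ell$ and quaternionic otherwise. Theorem \ref{t:spacing} thus gives the two laws predicted in \cite{GJS} for most choices of $(\log\ell)^{C}$ rotations. In model (B), it gives the GOE law in every sequence of irreducible representations of symmetric groups whose dimension diverges.

\medskip

As in \cite{CMS}, the proof is an induction on $\eta$. The law of $H$ is essentially unchanged if we move its parameters by an independent Gaussian displacement of variance $\eta$. The same generators therefore supply new randomness on every scale, and we use it to pass from $\eta$ to $\theta\eta$, with $\theta$ a negative power of $L$. For this, the derivatives of $H$, compressed to a spectral window of width $\eta$, have to be nearly free and to form a quantum expander. The main task is to show that these properties are inherited by the smaller window. The errors in one step are only negative powers of $L$, and there are about $L/\log L$ steps. Every control parameter must therefore contract, or be conserved almost exactly.

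Several tools come from earlier work. Moving the spectral parameter while adding a Gaussian component is the method of characteristics; see \cite{vSW}. Norms of Gaussian matrices were estimated through creation and annihilation operators in \cite{BKM,BKNPW}, and the role of crossings in matrix concentration goes back to \cite{Tr2,BBH}. On the last scale we obtain moment bounds from loop equations, as in \cite{BMP}, and we identify the limit with the theorem of Bourgade and Huang \cite{BH}.

Section \ref{s:prel} introduces the control parameters. In Section \ref{s:non} we carry out the induction, assuming Lemma \ref{l:step} for the single step. In Section \ref{s:opt} we derive the loop equations and prove Theorem \ref{t:law}. Section \ref{s:step} contains the proof of Lemma \ref{l:step}. Theorems \ref{t:sine} and \ref{t:spacing} are proved in Section \ref{s:univ}. The standard inequalities we use are stated in Appendix \ref{s:app}.

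\section{Preliminary results}\label{s:prel}

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, $Z^\tp$ for the transpose, $\tr=(\beta D)^{-1}\Tr$ and $G(z)=(H-z)^{-1}$, so that $m=\tr G$. Spaces are complexified when needed, and $D$ is always large. Constants $C,c$ which appear as exponents are absolute; other constants may depend on $\kappa$. A sum over $y$ is a dyadic sum.

An estimate holds \emph{with high probability} if it fails with probability at most $e^{-L^3}$. Each concentration inequality below is used with failure probability $e^{-L^4}$, at the cost of powers of $L$. This leaves room for all union bounds, which involve at most $D^{CL}$ events in total. All quantities are $D^C$-Lipschitz in the spectral parameters, so that estimates on a fine net extend to all values of these parameters.

\subsection{Averages over the group}
Let $u$ run over the standard basis of $\F$, which consists of $1$ and $\beta-1$ antisymmetric orthogonal matrices. If $Z=Z^\tp$ commutes with $\F$, then $\Tr uZ=0$ for $u\ne1$. For $\pi=\pi(\gamma)$ with $\gamma$ Haar distributed, Schur's lemma gives $\E\pi=0$ and
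\begin{equation}\label{eq:schur}
\E\,\pi Z\pi^\tp=\Pi_0Z:=\sum_uu\tr(u^\tp Z),\qquad \E\,\pi Z\pi=\frac1{\beta D}\sum_uuZ^\tp u,\qquad \E|\tr\pi Z|^2\le\frac{\|Z\|^2}{D^2}\,.
\end{equation}

We define vector fields $\partial_j$ on the parameter space, and call $A_j=\partial_jH$ the \emph{directions} of the model. Put $\pi_i=\pi(\gamma_i)$. In model (B), we take $\partial_i=\partial/\partial w_i$, so that $A_i=(2J)^{-1/2}(\pi_i+\pi_i^\tp)$. In model (A), let $(e_l)$ be an orthonormal basis of the Lie algebra of $\pi(\Gamma)$ for an invariant scalar product, normalized so that the Casimir operator is $\sum_le_l^2=-1$. We let $j=(i,l)$ and differentiate $\gamma_i$ along $e_l$. Then
\[
A_j=(2J)^{-1/2}(\pi_ie_l+e_l^\tp\pi_i^\tp),\qquad\sum_j\partial_jA_j=-H .
\]
In both models $\sum_jA_j^2\le2$. By \eqref{eq:schur}, the map $\Phi_0(Z)=\sum_jA_jZA_j$ has expectation
\begin{equation}\label{eq:EPhi}
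\E\,\Phi_0=\Pi_0+D^{-1}\mathcal T,
\end{equation}
where $\mathcal T$ is an average of maps $Z\mapsto\sum_lv_lZ^\tp v_l'$, and each of the families $(v_l)$, $(v_l')$ is a contraction both as a row and as a column. In particular $\mathcal T$ contracts $\|\cdot\|$ and $\|\cdot\|_2$.

\subsection{Rescaled variables and control parameters}
A \emph{triple} $(H,z,A)$ consists of $z=E+i\eta$ with $\eta>0$ and of real symmetric matrices $H$ and $A_j$ commuting with $\F$. We assume that their norms, their number, $|z|$ and $1/\eta$ are at most $D^{10}$. We set
\[
U=|H-z|^{-1/2},\qquad T=\eta U^2,\qquad B_j=\sqrt\eta\,UA_jU,\qquad M(\om)=U^{-1}G(\om)U^{-1}.
\]
The matrix $0\le T\le1$ is a cutoff to the spectral window, and $d=\Tr T^2=\beta D\eta\Im m(z)$ is the effective dimension of the window. For $\om$ in the disc $\DD=\{|\om-z|\le\eta/2\}$ we have $\|M(\om)^{\pm1}\|\le2$, and $\Im M(z)=T$.

We identify matrices with vectors in $\HH\otimes\HH$. Let $\Phi=\sum_jB_j\otimes B_j$, that is $\Phi(Z)=\sum_jB_jZB_j$, and let $\Pi$ be the orthogonal projection onto the span of the matrices $uT$. Define
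\begin{gather*}
\Psi=(1-\Pi)\Phi(1-\Pi),\qquad s(\om)=d^{-1}\Tr T\Phi(M(\om)),\\
Y(\om)=(1-\Pi)\Phi(M(\om))=\Phi(M(\om))-s(\om)T .
\end{gather*}
Let $Q(\om)$ be the block matrix with blocks $Q_{ji}=B_iM(\om)B_j$; note the order of the indices. Thus $s$ is the self-energy, $Y$ is its non-scalar part, $\Psi$ measures expansion, and $Q$ measures crossings.

For $W_1,W_2\ge0$, the Gram matrix $V(W_1,W_2)=(d^{-1}\Tr B_iW_1B_jW_2)_{ij}$ is positive and increasing in both arguments. Let $\nu_0=\|V(1,1)\|_2$. Let $\nu_1$ and $\nu_2$ be the suprema of $\|V(\Im M(\om_1),1)\|_2$ and $\|V(\Im M(\om_1),\Im M(\om_2))\|_2$ over $\om_1,\om_2\in\DD$. Let $b$ be the supremum, over $\om_1,\om_2$ in $\DD$ and its complex conjugate, of the Euclidean norm of the vector
\[
\mathbf b(\om_1,\om_2)=\left(d^{-1}\Tr B_jTM(\om_1)M(\om_2)\right)_j .
\]
We have
\begin{equation}\label{eq:gram}
\sum_j|\Tr B_jZ|^2\le\nu_0d\,\|Z\|_2^2,\qquad \nu_1,\nu_2,b^2\le C\nu_0 .
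\end{equation}
The triple is \emph{centered} if $\mathbf b(z,\bar z)=0$. We center a triple by subtracting $c_j=\tr(A_j\Im G(z))/\Im m(z)$ from $A_j$. This subtracts $\mathbf b_j(z,\bar z)T$ from $B_j$.

On $\HH^{\otimes4}$, let $\Pi_e$ be the projection $\Pi$ acting on the pair $e$ of factors. If $e$ and $e'$ have exactly one factor in common, contracting that factor gives
\begin{equation}\label{eq:overlap}
\|\Pi_e(Z_1\otimes\dots\otimes Z_4)\Pi_{e'}\|\le Cd^{-1}\|Z_1\|\cdots\|Z_4\| .
\end{equation}
Let $\mathcal N$ be the sum of the ranges of the six $\Pi_e$, and put
\[
\Delta=\sum_jB_j\otimes B_j\in\HH^{\otimes4},\qquad\mu=d^{-1}\operatorname{dist}(\Delta,\mathcal N).
\]
Since $\|\Delta\|_2=d\nu_0$, we have $\mu\le\nu_0$. Centering does not change $\mu$.

We call a triple \emph{$(\La,\ve)$-regular} if, for all $\om\in\DD$,
\begin{align}
&|s(z)|\le C,\qquad|s(\om)-s(z)|\le1/100,\tag{R0}\\
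&\Phi(1)\le\La(T+\ve),\qquad\Tr T+\Tr\Phi(1)\le\La d,\tag{R1}\\
&\|Q(\om)\|\le\ve,\qquad\|Y(\om)\|\le\ve,\tag{R2}\\
&\|Y(\om)\|_2\le\ve^{10}\sqrt d,\qquad\|\Psi\|\le\ve^{20},\tag{R3}\\
&\nu_0+1/d\le\ve^{100}.\tag{R4}
\end{align}

\subsection{Stability of the control parameters}
We will use the identity
\begin{equation}\label{eq:int}
\frac1{|x-i\eta|}=\frac2\pi\int_\eta^\infty\Im\frac1{x-it}\;\frac{dt}{\sqrt{t^2-\eta^2}}\,.
\end{equation}

\begin{lemma}\label{l:stab}
Let $\La\ge L$ and $\delta\le\La^{-2}$, and suppose that $\|\Phi(1)\|\le\La$ and $\Tr T+\Tr\Phi(1)\le\La d$. Replace $H$ by $H+R$, with $\|URU\|\le\delta$. Replace $A_j$ by $A_j+A_j'$, where $B_j'=\sqrt\eta\,UA_j'U$ satisfies $\sum_jB_j'^2\le\delta^2$ and $\sum_j\Tr B_j'^2\le\delta^2d$. Then each of $\|Q\|$, $\|Y\|$, $\|Y\|_2/\sqrt d$, $\|\Psi\|$, $s$, $\nu_0$, $\nu_1$, $\nu_2$, $b$ and $\mu$ changes by at most $\La^C\delta$, and $m(\om)$ changes by at most $\La^C\delta\Im m(z)$.
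\end{lemma}

\begin{proof}
We have $U^{-1}(H+R-\om)^{-1}U^{-1}=M(\om)+O(\delta\|M(\om)\|^2)$, on $\DD$ and on the vertical line above $z$. This gives the claim for $m$. If $\wt U$ is the new weight, \eqref{eq:int} shows that $U^{-1}\wt U^2U^{-1}=1+O(L\delta)$. Hence $\wt UU^{-1}=O_1(1+O(L\delta))$ with $O_1$ orthogonal and commuting with $\F$. The control parameters are invariant under conjugation by $O_1$. After this conjugation, $M$, $T$ and the row $(B_j)$ have changed by at most $\La^C\delta$ in operator norm. The last two have also changed by at most $\La^C\delta\sqrt d$ in Hilbert--Schmidt norm. The claims follow by inserting these bounds in the definitions.
\end{proof}

\section{Non-optimal bound on $m-m_{sc}$}\label{s:non}

\subsection{One step of the induction}
The following lemma concerns a deterministic triple. Its proof is the main part of the paper and is given in Section \ref{s:step}.

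\begin{lemma}\label{l:step}
There are absolute constants $C_0,C_1$ with the following property. Let $\La\ge L^5$, $\theta\le\La^{-C_0}$ and $\ve\le\theta^{C_0}$. Let $(H,z,A)$ be centered and $(\La,\ve)$-regular, with $\Im s(z)=1-\theta$. For a standard Gaussian vector $g$, set
\[
H'=H+\sqrt\eta\sum_jg_jA_j,\qquad z'=z-\eta s(z),
\]
so that $\Im z'=\theta\eta$. Denote by primes the quantities of the triple obtained by centering $(H',z',A)$. With high probability, this triple satisfies (R2) and (R3) with $\ve$ replaced by $\theta^{1/50}\ve$, and
\begin{gather*}
\|\Phi'(1)\|\le\La^C,\qquad\Tr T'+\Tr\Phi'(1)\le\La^Cd',\qquad\mu'\le\La^C\mu,\\
|s'(\om')-s(z)|\le C\theta,\qquad|m'(\om')-m(z)|\le C\theta\Im m(z)\qquad(\om'\in\DD').
\end{gather*}
Moreover, $\nu:=\nu_0+\La^{C_1}\nu_1+\La^{2C_1}\nu_2+\La^{10C_1}b^2$ satisfies
\begin{equation}\label{eq:nustep}
\nu'\le(1+C/\La)\,\nu+\La^C/d' .
\end{equation}
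The exponents $C$ do not depend on $C_0$, which may be increased.
\end{lemma}

In this section and the next we fix
\[
\La=L^5,\quad\theta=\La^{-2C_0},\quad\ve=\theta^{2C_0},\quad d_*=\ve^{-200},\quad\eta_0=d_*^{-100},\quad\eta_*=d_*/D .
\]
We choose $C_*$ so large that $J$ exceeds a sufficiently high power of $1/\eta_0$.

\subsection{Bounds on the initial scale}
We may assume that $|w_i|\le L^3$; truncations of this kind change the expectations below by negligible amounts. Let $\sA$ be the row $(A_j)$ and let $\Im\om\ge\eta_0^2/2$. Let $F$ be either $G(\om)$ or the block matrix $G(\om)^*\sA^*\sA G(\om)$. Let $f_1,\dots,f_J$ be identically distributed linear maps on matrices, with $\|f_iZ\|\le L^C\|Z\|$, such that the $(\gamma_i,w_i,f_i)$ are independent. Then, with high probability,
\begin{equation}\label{eq:dec}
\Big\|\frac1J\sum_if_iF-(\E f_1)F\Big\|\le J^{-1/5}.
\end{equation}
To see this, divide the generators into blocks $I$ of size about $\sqrt J$. Define $F^I$ by deleting the terms with $i\in I$ from $H$ and $\sA$. By the matrix Bernstein inequality, $\|F-F^I\|\le\eta_0^{-C}J^{-1/4}$. Since $F^I$ is independent of $(f_i)_{i\in I}$, the same inequality shows that the average of $f_iF^I$ over $I$ is within $\eta_0^{-C}J^{-1/4}$ of $(\E f_1)F^I$. Averaging over the blocks gives \eqref{eq:dec}.

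\begin{lemma}\label{l:init}
The following holds with high probability, for any value of $\sigma$. For $|\Re\om|\le2-\kappa/4$ and $\eta_0^2/2\le\Im\om\le1$,
\[
|m(\om)-m_{sc}(\om)|+\|\Phi_0(G(\om))-m_{sc}(\om)\|\le\eta_0 .
\]
For $|E|\le2-\kappa/2$ and $\eta_0^2\le\eta\le\eta_0$, the quantities $\|Q\|$, $\|Y\|$, $\|Y\|_2/\sqrt d$, $\|\Psi\|$, $\nu$, $|s-m_{sc}|$ and $\sum_jc_j^2$ of the centered triple are at most $\eta_0$.
\end{lemma}

\begin{proof}
Write \eqref{eq:H} as $\sum_ih_i$, and let $G_i$ be the resolvent of $H-h_i$. Then $G=G_i-G_ih_iG_i+O(\eta_0^{-C}/J)$. By \eqref{eq:schur},
\[
1+\om\,\E m=\sum_i\E\tr h_iG=-\E m^2+O(\eta_0^{-C}J^{-1/2}).
\]
The same expansion shows that the martingale increments of $m$ are at most $\eta_0^{-C}J^{-1/2}$. By the last bound in \eqref{eq:schur}, their conditional variances are at most $\eta_0^{-C}J^{-2}$. Freedman's inequality gives $|m-\E m|\le\eta_0^{-C}J^{-1/2}$. The second root of $x^2+\om x+1$ has imaginary part at most $-c$, and therefore $|m-m_{sc}|\le J^{-1/5}$.

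By \eqref{eq:dec} and \eqref{eq:EPhi}, $\|\Phi_0(G)-m\|\le2J^{-1/5}$. The matrix Bernstein inequality on $\HH\otimes\HH$ gives $\|\Phi_0-\Pi_0\|\le J^{-1/5}$, whence
\[
\|(\tr A_iA_j)_{ij}\|_2=(\beta D)^{-1}\|\Phi_0\|_2\le2J^{-1/5}.
\]
The block matrix $Q_0=(A_iGA_j)_{ji}$ satisfies $Q_0^*Q_0=(\Phi_0\otimes\id)(G^*\sA^*\sA G)$. By \eqref{eq:dec} we may replace $\Phi_0$ by \eqref{eq:EPhi}. The term $\Pi_0$ contributes at most $\eta_0^{-C}\|(\tr A_iA_j)_{ij}\|$. The other term contributes at most $\eta_0^{-C}/D$, because the partial transpose $(A_jA_i)_{ij}$ of $\sA^*\sA$ has norm at most $2$. Hence $\|Q_0\|\le\eta_0^{-C}J^{-1/10}$.

Passing to the rescaled variables costs a factor $\eta_0^{-C}$. By \eqref{eq:gram}, $\sum_jc_j^2\le\eta\nu_0$, so that centering is covered by Lemma \ref{l:stab}.
\end{proof}

\subsection{Separation of a Gaussian component}

\begin{lemma}\label{l:split}
Let $t\le\eta_0/2$, and $t\le\sigma^2$ in model (B). One can write
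\[
H=\varrho\wt H+\sqrt t\sum_jg_j\wt A_j+R,\qquad A_j=\wt A_j+A_j' ,
\]
where $|\varrho-1|\le t$, $\wt H$ is a model of the same type with directions $\wt A_j$, and $g$ is an independent standard Gaussian vector. In model (B), $\tilde\sigma^2\ge\sigma^2-t$. If $U,T$ belong to $(\wt H,z)$, with $|E|\le2-\kappa/2$ and $ct\le\eta\le2t$, then with high probability
\[
\|URU\|^2+\Big\|\eta^{-1}\sum_jA_j'TA_j'\Big\|\le L^C\eta_0 .
\]
\end{lemma}

\begin{proof}
In model (B), take $\varrho=\sqrt{1-t}$ and $R=A_j'=0$. In model (A), let $\tilde\gamma_i$ be Haar distributed, $Z_i=\sum_lg_{il}e_l$ and $\pi_i=\tilde\pi_ie^{\sqrt tZ_i}$. The $\pi_i$ have the right law, and we may assume that $\|Z_i\|\le L^3$. The matrix $\E e^{\sqrt tZ_i}$ is symmetric and commutes with $\pi$. It is therefore a scalar $\varrho\in[1-t,1]$. We obtain
\[
R=(2J)^{-1/2}\sum_i(\tilde\pi_iW_i+W_i^\tp\tilde\pi_i^\tp),\qquad W_i=e^{\sqrt tZ_i}-\varrho-\sqrt tZ_i,
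\]
where $\E W_i=0$ and $\|W_i\|\le L^Ct$. We have
\[
T\le T_0:=C\eta_0\Big(1+\sum_{\eta_0\le y\le1}\Im\wt G(E+iy)\Big),
\]
and $\tr T_0\le CL\eta_0$ by Lemma \ref{l:init}. Given $\wt H$, the matrix $URU=\eta^{-1}T^{1/2}RT^{1/2}$ is a sum of independent centered terms of norm at most $L^CJ^{-1/2}$. Its variance is bounded by the norm of
\[
\frac1{\eta^2J}\sum_i\E_g\left[\tilde\pi_iW_iT_0W_i^\tp\tilde\pi_i^\tp+W_i^\tp\tilde\pi_i^\tp T_0\tilde\pi_iW_i\right].
\]
By \eqref{eq:dec} and \eqref{eq:schur}, this is at most $L^C(\tr T_0+J^{-1/5})$. The matrix Bernstein inequality gives the bound on $URU$. The second bound follows directly from \eqref{eq:dec} and \eqref{eq:schur}, with $W_i/\eta$ replaced by $\eta^{-1/2}(e^{\sqrt tZ_i}-1)e_l$ and $\E_g$ replaced by the sum over $l$.
\end{proof}

\subsection{Induction on $\eta$}

\begin{proposition}\label{p:ind}
With high probability, for all $|E|\le2-3\kappa/4$ and $\eta_*\le\eta\le\eta_0$, the centered triple of the model is $(\La,\ve)$-regular, and
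\[
|s(z)-m_{sc}(E)|+|m(z)-m_{sc}(E)|\le\theta^{1/4},\qquad\sum_jc_j^2\le C\eta_0 .
\]
For $\eta=\eta_*$ we also have $\mu\le d_*^{-3}$.
\end{proposition}

\begin{proof}
Let $y_k=\max(\eta_*,\theta^k\eta_0^2)$. We prove the following statement by induction on $k\le L$, for all models with $\sigma^2\ge k\eta_0$ in case (B). With high probability, for $|E|\le2-\kappa/2-k\eta_0^{1/3}$ and $y_k\le\eta\le\eta_0$, the centered triple satisfies (R2), (R3) and
\begin{equation}\label{eq:Sk}
\begin{gathered}
|s(\om)-m_{sc}(E)|+|m(\om)-m_{sc}(E)|\le(k+1)\theta^{1/2}\qquad(\om\in\DD),\\
\nu\le(k+1)\Big(1+\frac1L\Big)^k\eta_0^{1/4}+\frac1{\theta D\eta},\qquad\mu\le d_*^{-4}\max\Big(1,\frac{d_*^5}{D\eta}\Big)^{1/4}.
\end{gathered}
\end{equation}
For $k=0$ this follows from Lemma \ref{l:init}.

We first check that the statement implies regularity. Conditions (R0) and (R4) are clear. Fix $E$, write $G_y=G(E+iy)$, and let $c(y)$ be the centering vector at $E+iy$. Applying \eqref{eq:gram} at height $2y$ to the matrix $U^{-2}|G_y|^2\le2T/y$, we find $|c(y)-c(2y)|\le C\sqrt y$. Thus $|c(\eta)-c(y)|^2\le Cy$ for dyadic multiples $y\le\eta_0$ of $\eta$, and $|c(\eta)|^2\le C\eta_0$. Put $\mathring A_j=A_j-c_j(\eta)$. Using (R2) at height $y\le\eta_0$, Lemma \ref{l:init} for $\eta_0\le y\le1$ and the trivial bound for $y\ge1$, we get
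\begin{equation}\label{eq:allscales}
\sum_j\mathring A_j(\Im G_y)\mathring A_j\le C+2\ve|H-E-iy|/y .
\end{equation}
The right side decreases with $y$. Since $|G_\eta|\le C\sum_{\eta\le y\le D}\Im G_y$, it follows that $\Phi(1)\le CL(T+\ve)$ and $\Tr T\le CLd$. Applying \eqref{eq:allscales} at the larger of two heights, we also get $\Tr\Phi(1)\le C\eta\sum_{y\le y'}\Tr|G_y|\le CL^3d$. This proves (R1), with a constant that does not depend on $k$.

Now fix a point $z'$ in the domain of step $k+1$, with $\eta'=\Im z'\le y_k$. Apply Lemma \ref{l:split} with $t=C\eta'/\theta$, for a large $C$. By induction, the statement of step $k$ holds for $\wt H$. For a point $z$, let $c(z)$ and $s_z$ belong to the centered triple of $(\wt H,z)$, and put $e(z)=(\varrho-1)\Re z+\sqrt t\,c(z)\cdot g$. We have $|c(z)\cdot g|\le\|\sum_jg_j\wt A_j\|\le L^3$ with high probability. Hence the continuous map
\[
z\mapsto z'+t\,s_z(z)-e(z)
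\]
sends the rectangle $|\Re(z-z')|\le\eta_0^{1/3}$, $ct\le\Im z\le2t$ into itself. It has a fixed point $z=E+i\eta$, and $\eta'/\eta$ is comparable to $\theta$. At this point,
\[
H-z'=\Big[\wt H+\sqrt t\sum_jg_j(\wt A_j-c_j(z))-(z-ts_z(z))\Big]+R+(\varrho-1)(\wt H-E).
\]
The bracket is the matrix $H'-z'$ of Lemma \ref{l:step}, for the centered directions multiplied by the bounded factor $\sqrt{t/\eta}$, and with parameters $\La$, $C\ve$ and $\eta'/\eta$. The fixed point depends on $g$. We therefore apply the lemma, conditionally on $\wt H$, at all points of a fine net at which $1-t\Im s_z(z)/\eta$ is comparable to $\theta$.

It remains to add the last two terms, to add the $A_j'$, and to center again. In the weight of the bracket, these perturbations satisfy the assumptions of Lemma \ref{l:stab} with $\delta=\theta^{-C}\eta_0^{1/2}$. This follows from Lemma \ref{l:split} and the bound $\|U'U^{-1}\|\le\theta^{-1}$ of Lemma \ref{l:W} below. They change the control parameters by $O(\eta_0^{1/3})$.

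The gain $\theta^{1/50}$ now restores (R2) and (R3). The first line of \eqref{eq:Sk} deteriorates by $O(\theta)$. The bound on $\nu$ follows from \eqref{eq:nustep}; the factor $t/\eta$ cancels because $\nu$ is homogeneous in the directions. If $D\eta'\ge\theta^2d_*^5$, the bound on $\mu$ follows from $\mu\le\nu$. Otherwise it follows from $\mu'\le\La^C\mu$, since $2\La^C\le(\eta/\eta')^{1/4}$. This completes the induction.
\end{proof}

Lemma \ref{l:init} and Proposition \ref{p:ind} prove part i) of Theorem \ref{t:law}.

\section{Optimal bound on $m-m_{sc}$; proof of Theorem \ref{t:law}}\label{s:opt}

In this section $\eta=\eta_*$, $z=\hat E+i\eta$, and $\mathring A_j=A_j-c_j$ are the directions centered at $z$.

\subsection{The covariance on the last scale}
The next lemma says that, near $\hat E$, the directions have the covariance of the Gaussian ensemble with index $\beta$. For a function $F$ of $H$, put $N(F)=\eta^{-1}\tr|F||H-z|$.

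\begin{lemma}\label{l:cov}
On the event of Proposition \ref{p:ind}, with $\alpha_*=\Im s(z)/\Im m(z)$, all functions $F_1,F_2$ of $H$ satisfy
\begin{align*}
\sum_j\tr\mathring A_jF_1\mathring A_jF_2&=\alpha_*\Big[\tr F_1\tr F_2+\frac{2-\beta}{\beta D}\tr F_1F_2\Big]+O(\ve)N(F_1)N(F_2),\\
\sum_j\tr\mathring A_jF_1\,\tr\mathring A_jF_2&=\frac{2\alpha_*}{\beta D^2}\tr F_1F_2+O(\ve/D)N(F_1)N(F_2).
\end{align*}
\end{lemma}

\begin{proof}
Let $W$ be the Gaussian ensemble of symmetric matrices commuting with $\F$. We normalize it so that $\E WFW=D\tr F+(2/\beta-1)F$ and $\E W\Tr(WF)=2F$ for functions $F$ of $H$. It is a multiple of $\sum_uuW_0u^\tp$, with $W_0$ a GOE matrix on $\HH$. Hence
\[
\Delta_W=\beta d^{-1}\Im s(z)\;\E\,(T^{1/2}WT^{1/2})^{\otimes2}
\]
belongs to $\mathcal N$. Put $\wt\Delta=\Delta-\Delta_W$. Contracting $\wt\Delta$ with $uT$ over the pair $\{1,2\}$ or $\{3,4\}$ gives $O(1/d)T^3$, by centering. Over any other pair it gives $\pm u(\Im Y(z)+O(1/d)T^3)$. By (R2) and (R3), for every product $x=x_1\otimes\dots\otimes x_4$ of unit vectors,
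\[
|\langle x,\Pi_e\wt\Delta\rangle|\le C\ve/d,\qquad\|\Pi_e\wt\Delta\|_2\le C\ve,\qquad\|\Pi_e\Pi_{e^c}x\|_2\le C/d .
\]
By \eqref{eq:overlap}, the projection onto $\mathcal N$ is within $C/d$ of the sum of the three projections $\Pi_e+\Pi_{e^c}-\Pi_e\Pi_{e^c}$. The component of $\wt\Delta$ orthogonal to $\mathcal N$ has norm $d\mu\le C/d^2$. It follows that $\|\wt\Delta\|_2\le C\ve$, and then that $|\langle x,\wt\Delta\rangle|\le C\ve/d$. Now expand both sums in an eigenbasis of $H$. The tensor $\Delta_W$ gives the main terms and $\wt\Delta$ gives the errors.
\end{proof}

\subsection{Loop equations}
Let $w,w_1,\dots,w_n$ be points such that the differences $w-\hat E$ and $w_l-\hat E$ are deterministic, have modulus at most $\eta$, and have imaginary part of modulus at least $c/D$. Put
\[
P(w)=m(w)^2+Em(w)+1,\qquad\Xi=1+|\zeta|+\tr|G(z)|+\tr|G(w)|+\sum_l\tr|G(w_l)| .
\]

\begin{lemma}\label{l:loop}
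Let $\Theta$ be a fixed polynomial in $m(w_1),\dots,m(w_n)$, with partial derivatives $\Theta_l$. Then
\begin{multline}\label{eq:loop}
\Big|\E\Big[\Big(P(w)+\frac{2-\beta}{\beta D}\tr G(w)^2\Big)\Theta+\frac2{\beta D^2}\sum_l\Theta_l\tr G(w)G(w_l)^2\Big]\Big|\\
\le C\theta^{1/4}\,\E\,\Xi^2\Big(|\Theta|+\sum_l|\Theta_l|\Big)+e^{-L^2}.
\end{multline}
\end{lemma}

\begin{proof}
Let $F=G(w)-G(z)$ and $f_j=\tr\mathring A_jF$, and set $\nabla_j=\partial_j+c_j\partial_{\hat E}$. Then $\nabla_jG=-G\mathring A_jG$ at each of our spectral parameters. We integrate by parts in the parameters of $H$ and in $\zeta$:
\begin{equation}\label{eq:ibp}
\E\sum_j\nabla_j(f_j\Theta)=\E\Big[\big(\xi+\sqrt D\,\zeta c-\partial_{\hat E}c\big)\cdot f\;\Theta\Big].
\end{equation}
Here $\xi=0$ in model (A), while in model (B) it is the vector of centered weights divided by $\sigma^2$. All terms have second moments bounded by $D^C$. We may therefore work on the event of Proposition \ref{p:ind} and assume that $|\xi|\le L^4\sqrt J$.

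We have $N(F)\le2\Xi$, $N(G(z)^2)\le\Xi/\eta$ and $N(G(w_l)^2)\le CD\Xi$. By Lemma \ref{l:cov}, $|f|\le CD^{-1/2}\Xi$. Since $\partial_{\hat E}c_j=\tr(\mathring A_j\Im(G(z)^2))/\Im m(z)$, the lemma also gives $|f\cdot\partial_{\hat E}c|\le C\ve\Xi^2$. Using $|c|^2\le C\eta_0$ and $J\le D^{1/2}$, we see that the integrand on the right of \eqref{eq:ibp} is $O(\ve\Xi^2|\Theta|)$.

Put $h(w)=\sum_j\tr\mathring A_jG(w)\mathring A_jG(w)$. We insert $G(w)=G(z)+F$, and use (R2) for the mixed terms and Lemma \ref{l:cov} for the term quadratic in $F$. This gives
\begin{equation}\label{eq:h}
h(w)-h(z)=2s(z)\tr F+\alpha_*\Big[(\tr F)^2+\frac{2-\beta}{\beta D}\tr G(w)^2\Big]+O(\ve\Xi^2).
\end{equation}
Differentiating $f_j$ and $c_j$, we find
\[
\sum_j\nabla_jf_j=-(h(w)-h(z))+\frac{\Im h(z)}{\Im m(z)}\tr F+O(\eta\Xi).
\]
The error comes from $\sum_j\partial_jA_j=-H$ in model (A), whose contribution is $\tr F\tr(H\Im G(z))/\Im m(z)-\tr HF$. By \eqref{eq:h} at $w=\bar z$,
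\[
\frac{\Im h(z)}{\Im m(z)}=2s(z)+\alpha_*(m(\bar z)-m(z))+O(\ve\Xi^2).
\]
Thus $s(z)$ cancels, and
\[
\sum_j\nabla_jf_j=-\alpha_*\Big[(m(w)-m(z))(m(w)-m(\bar z))+\frac{2-\beta}{\beta D}\tr G(w)^2\Big]+O(\ve\Xi^2).
\]
Lemma \ref{l:cov} also gives
\[
\sum_jf_j\nabla_jm(w_l)=-\frac{2\alpha_*}{\beta D^2}\tr G(w)G(w_l)^2+O(\ve\Xi^2).
\]
We insert the last two equations in \eqref{eq:ibp}, and use $\alpha_*=1+O(\theta^{1/4})$ and $m(z)=m_{sc}(E)+O(\theta^{1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:law}]
For heights above $\eta_*$, part ii) follows from Lemma \ref{l:init} and Proposition \ref{p:ind}. Let $w=\hat E+iy$ with $1/D\le y\le\eta_*$, and put $x=1/(Dy)$. Let $p=(\E|P(w)|^{2q})^{1/2q}$, and let $p_*$ be the maximum of $p$ over these $y$. We have $|m|^2\le C(1+|P|)$. Moreover, $\tr|G(w)|$ is bounded by a constant plus a sum of $O(L)$ values of $C\Im m$ at heights at least $y$. Hence $(\E\,\Xi^{4q})^{1/2q}\le C_qL^2(1+p_*)$.

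Apply Lemma \ref{l:loop} with $\Theta=P(w)^{q-1}P(\bar w)^q$. We use $D^{-1}\tr|G|^2=x\Im m$, $D^{-2}\tr|G|^3\le x^2\Im m$ and H\"older's inequality. With $\delta=L^2\theta^{1/4}$, we get
\[
p^{2q}\le C_q\big[x(1+p)^{1/2}+\delta(1+p_*)\big]p^{2q-1}+C_q\big[x^2(1+p)+\delta(1+p_*)^{3/2}\big]p^{2q-2}+e^{-L^2}.
\]
At the maximizing $y$ this shows that $p_*\le C_q$. For general $y$ it then gives $p\le C_q(x+\sqrt\delta)\le C_q(x+1/L)$. Since $\Im m>0$, we have $|m(w)-m_{sc}(E)|\le|P(w)|/\Im m_{sc}(E)$. Markov's inequality completes the proof.
\end{proof}

\section{Proof of Lemma \ref{l:step}}\label{s:step}

In this section $\La,\theta,\ve$ are as in Lemma \ref{l:step}. No exponent $C$ depends on $C_0$. By taking $C_0$ large, we can therefore bound $\La^C$ by any prescribed positive power of $1/\theta$, and $\theta^{-C}$ by any prescribed positive power of $1/\ve$. Until the very end, primes refer to the triple $(H',z',A)$ before centering, and $z'=E'+i\theta\eta$.

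\subsection{The new resolvent in the old variables}
Put $\alpha=\Im s(z)=1-\theta$. Since $\Phi(uT)=u(\alpha T+\Im Y(z))$, condition (R3) gives
\begin{equation}\label{eq:exp}
\|\Phi-\alpha\Pi\|\le C\ve^{10}.
\end{equation}
Let $X=\sum_jg_jB_j$. For unit vectors $x,x'$ we have $\sum_j|\langle x,B_jx'\rangle|^2=\langle xx^*,\Phi(x'x'^*)\rangle\le C\ve^{10}$. Thus $g\mapsto X$ is $C\ve^5$-Lipschitz for the operator norm. Let $\chi$ be the spectral projection of $T$ onto $[0,\La^{-10}]$. By (R1), the matrix Khintchine inequality and Gaussian concentration, the convex set
\[
\Omega=\{g:\|X\|\le\La^2,\ \|\chi X\chi\|\le\La^{-3}\}
\]
has probability at least $1-e^{-1/\ve}$.

Let $\CC=\{\om':|\om'-z'|\le\min(\eta/8,\Im\om')\}$, a set containing $\DD'$. By (R0) and the contraction principle, for $\om'\in\CC$ there is a unique $\om$ with
\[
\om=\om'+\eta s(\om),\qquad|\om-z|\le2|\om'-z'| .
\]
We always pair $\om'$ with this $\om$, and write $M,s,Y,Q$ for the values at $\om$. Define
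\[
\GG=\GG(\om')=U^{-1}(H'-\om')^{-1}U^{-1}=(M^{-1}+sT+X)^{-1}.
\]
All definitions and estimates extend by complex conjugation to the lower half-plane.

Put $S=U'U^{-1}$, $\WW=S^\tp S$ and $Z^\sharp=\theta SZS^\tp$. Then $B_j'=\sqrt\theta\,SB_jS^\tp$, $T'=T^\sharp$ and $S^\tp M'S=\GG$. Consequently
\begin{equation}\label{eq:new}
Q'=F_Q^\sharp,\qquad\Phi'(M')-sT'=F_Y^\sharp,\qquad\Phi'(1)=\Phi(\WW)^\sharp,
\end{equation}
where $F_Q=(B_i\GG B_j)_{ji}$ and $F_Y=\Phi(\GG)-sT$.

\begin{lemma}\label{l:W}
On $\Omega$ we have $\|\GG\|\le\La^C/\theta$ and
\begin{equation}\label{eq:W}
\WW\le1+\La^{-1}+\La^C\sum_{\theta\eta\le y\le\eta/8}\Im\GG(E'+iy).
\end{equation}
In particular $\|S\|^2\le\La^C/\theta$, and the map $Z\mapsto Z^\sharp$ increases norms by a factor at most $\La^C$.
\end{lemma}

\begin{proof}
Let $x'=\GG^{-1}x$. Taking the imaginary part of $\langle x,x'\rangle$ gives $\theta\langle x,Tx\rangle\le2|x||x'|$. The matrix $M^{-1}+sT$ commutes with $\chi$, and its modulus is at least $1/3$ on the range of $\chi$. Thus $|\chi x|\le C|x'|+C\La^2|(1-\chi)x|$. Together with $|(1-\chi)x|^2\le\La^{10}\langle x,Tx\rangle$, this proves the first claim.

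Let $y_0=\La^{30}\eta$. For real $x$ we have
\[
|x-i\theta\eta|^{-1}\le|x-iy_0|^{-1}+\La^C\sum_{\theta\eta\le y\le\eta/8}\Im(x-iy)^{-1}.
\]
It remains to show that $U^{-1}|H'-E'-iy_0|^{-1}U^{-1}\le1+\La^{-1}$. For $t\ge y_0$, the normal matrix $Z_t=U(H-E'-it)U$ has modulus at least $1/2$, and at least $\La^{20}$ on the range of $1-\chi$. Hence $\||Z_t|^{-1/2}X|Z_t|^{-1/2}\|\le C\La^{-3}$, and
\[
\|(Z_t+X)^{-1}-Z_t^{-1}\|\le C\La^{-3}\min(1,D^C/t).
\]
By \eqref{eq:int}, replacing $H'$ by $H$ costs $CL\La^{-3}$. Finally, $|H-z||H-E'-iy_0|^{-1}\le1+C\eta/y_0$.
\end{proof}

On $\Omega$, the function $\GG$ is $\theta^{-C}\ve^5$-Lipschitz. We apply Gaussian concentration to such functions after composing them with the nearest point projection onto $\Omega$. In all other arguments, functions built from $\GG$ are set to zero outside $\Omega$.

\subsection{Factorization of the resolvent}
On the Gaussian $L^2$ space, multiplication by $g_j$ equals $a_j+a_j^*$, where $a_j=\partial/\partial g_j$. Thus $X=\sa+\sa^*$ with $\sa=\sum_jB_ja_j$. For vector-valued polynomials $v,v_j$ of degree at most $n$,
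\begin{equation}\label{eq:ccr}
\sum_j\|a_jv\|^2\le n\|v\|^2,\qquad\Big\|\sum_ja_j^*v_j\Big\|^2\le(n+1)\sum_j\|v_j\|^2 .
\end{equation}
Let $\|F\|_{(n)}$ be the norm of the restriction of an operator $F$ to these polynomials. Degrees are always at most a constant times $\theta^{-4}$, and operator inequalities are meant on polynomials of such degree. We write $F\approx F'$ if $\|F-F'\|_{(n)}\le\theta^{-C}\ve$ for all such $n$. For a matrix function $F$, put $\|F\|_*=(\E\|F(g)\|^{2p})^{1/2p}$ with $p=\lceil L^4\rceil$. Then $\|F(g)\|\le2\|F\|_*$ with high probability.

\begin{lemma}\label{l:transfer}
Let $F$ be a sum of boundedly many products, of bounded length, of resolvents $\GG$ and deterministic matrices of size and norm at most $D^C$. There is a matrix polynomial $P$ of degree $O(\theta^{-3})$ with $\|F-P\|_{(n)}+\|F-P\|_*\le D^{-10}$, and likewise for the adjoints. Every matrix polynomial of this size and degree satisfies $\|P\|_*\le2\|P\|_{(\theta^{-4})}$.
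\end{lemma}

\begin{proof}
Let $q\le2p$. Applying $(P^*P)^q$ to constant vectors produces only degrees below $\theta^{-4}$. Hence $\E\Tr(P^*P)^q\le D^C\|P\|_{(\theta^{-4})}^{2q}$, which proves the last claim.

On $\Omega$, write $\GG=(Z^*Z)^{-1}Z^*$ with $Z=\GG^{-1}$, and expand in powers of $1-\La^{-5}Z^*Z$. By Lemma \ref{l:W}, the first $\theta^{-3}$ terms give an error at most $e^{-L^2}$. This defines $P$. By hypercontractivity, $\|1_{\Omega^c}v\|\le3^{n/2}e^{-1/(4\ve)}\|v\|$ for polynomials $v$ of degree $n$. We apply this to $Pv$ for the norm $\|\cdot\|_{(n)}$, and we use H\"older's inequality and the moment bound with $q=2p$ for the norm $\|\cdot\|_*$. In both cases $\Omega^c$ is negligible.
\end{proof}

Define
\[
K=-M\sa^*,\qquad\wt K=-\sa M,\qquad R=\sum_{0\le i<\theta^{-2}}K^i,\qquad\wt R=\sum_{0\le i<\theta^{-2}}\wt K^i .
\]
Since $\wt K(\om)^*=K(\bar\om)$, each estimate for $K$ has a counterpart for $\wt K$. The commutation relations give
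\begin{equation}\label{eq:E}
\EE:=\sa M\sa^*-sT=Y+\sum_{i,j}a_j^*Q_{ji}a_i .
\end{equation}
Let $\sB$ be the row $(B_j)$. Then $\sB Kv=-\sum_ja_j^*(Qv)_j$. By \eqref{eq:ccr} and (R2),
\begin{equation}\label{eq:small}
\|\EE\|_{(n)}+\|\sB K\|_{(n)}\le2(n+1)\ve .
\end{equation}

\begin{lemma}\label{l:fact}
We have $\|K^i\|_{(n)}\le\La^C(1-c\theta)^i$ for $i\le\theta^{-3}$. With $\GG_0=RM\wt R$,
\[
\GG\approx\GG_0,\qquad\|\GG-\GG_0-\GG_0\EE\GG_0\|_{(n)}\le\theta^{-C}\ve^2 .
\]
\end{lemma}

\begin{proof}
We have $M^*TM=(\eta/\Im\om)\Im M$ and $\eta\Im s=\Im\om-\Im\om'$. So \eqref{eq:E} gives
\[
K^*TK\le(1-\theta/3)T+\theta^{-C}\ve .
\]
The operator $\sa^*$ is the part of $X$ which raises the Hermite degree. By hypercontractivity and the definition of $\Omega$, it follows that $\|\sa^*\|_{(n)}\le2\La^2$ and $\|\chi\sa^*\chi\|_{(n)}\le2\La^{-3}$. Write $\sa^*=\chi\sa^*\chi+\chi\sa^*(1-\chi)+(1-\chi)\sa^*$, and use $1-\chi\le\La^{10}T$ and the previous inequality. We get
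\[
K^*K\le\tfrac14+\La^CT .
\]
These two inequalities give $K^{*i}TK^i\le(1-\theta/6)^i$ and $K^{*i}K^i\le4\La^C(1-\theta/6)^i$, by induction on $i$. Therefore $R$ and $\wt R$ invert $1-K$ and $1-\wt K$ up to errors $e^{-c/\theta}$. Since
\[
M^{-1}+sT+X=(1-\wt K)M^{-1}(1-K)-\EE,
\]
we obtain $\GG=\GG_0+\GG\EE\GG_0$ up to a negligible error. We iterate this identity once.
\end{proof}

The operator $\GG$ is bounded on the whole space, and $\GG_0$ raises the degree by at most $\theta^{-2}$. Hence these approximations can be multiplied.

\subsection{Operators with small trace}
Let $Z$ be a deterministic matrix on $\HH\otimes\mathbb C^k$, with $k\le D^C$. Using the partial trace over $\HH$, put
\[
[Z]=\|d^{-1}\Tr_\HH(Z^*Z+ZZ^*)\|^{1/2}.
\]
The next lemma says that powers of $K$ leave any subspace of small trace after $r=\lceil L^2\rceil$ steps.

\begin{lemma}\label{l:escape}
Let $W\ge0$. For $i\le\theta^{-3}$ there are deterministic matrices $W_i\ge0$ with
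\[
K^{*i}WK^i\le W_i+\theta^{-C}[W],\qquad\Tr_\HH W_i^2\le4^{-i}\Tr_\HH W^2 ,
\]
and $\|W_i\|\le[W]$ for $i\ge r$. Consequently, for $\|Z\|\le1$ we have with high probability
\begin{equation}\label{eq:wegner}
\|Z^\sharp\|\le\La^C\theta\|Z\|+\theta^{-C}[Z]+D^{-9}.
\end{equation}
\end{lemma}

\begin{proof}
Let $n$ be the maximal degree. By \eqref{eq:ccr}, $K^*WK\le(n+1)(\Phi\otimes\id)(M^*WM)$. We split $\Phi=\alpha\Pi+(\Phi-\alpha\Pi)$. By the Cauchy--Schwarz inequality, the first part has norm at most $Cn[W]$. Let $W_1$ be the absolute value of the second part. Applying \eqref{eq:exp} block by block gives $\Tr_\HH W_1^2\le(Cn\ve^{10})^2\Tr_\HH W^2$. We iterate, using Lemma \ref{l:fact} for the scalar terms. For $i\ge r$ we have $\|W_i\|^2\le\beta D\|\Tr_\HH W_i^2\|\le[W]^2$.

It follows that $\|W^{1/2}R\|_{(n)}^2\le\La^C\|W\|+\theta^{-C}[W]$. By Lemmas \ref{l:fact} and \ref{l:transfer}, a bound of the same form holds for $\|W^{1/2}\GG W^{1/2}\|$ with high probability. By \eqref{eq:W} it holds for $\|SW^{1/2}\|^2$. To get \eqref{eq:wegner}, take $W=|\Re Z|$ and $W=|\Im Z|$.
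\end{proof}

\begin{lemma}\label{l:short}
For $2r<i\le\theta^{-2}$ we have $\|\EE K^i\|_{(n)}+\|\sB K^i\|_{(n)}\le\ve^3$.
\end{lemma}

\begin{proof}
We have $[Y^*Y]\le2\ve^{11}$, so Lemma \ref{l:escape} gives $\|YK^i\|_{(n)}\le\ve^4$. Next, $Q^*Q=(\Phi\otimes\id)(M^*\sB^*\sB M)$. Here $[\sB^*\sB]^2\le C\La\nu_0$ and $\|\sB^*\sB\|_2^2\le2\La^2d$. Splitting $\Phi$ as above, we get
\[
Q^*Q\le W+\ve^{10},\qquad W\ge0,\qquad\|W\|_2\le C\La\ve^{10}\sqrt d .
\]
Thus $\|QK^l\|_{(n)}\le\ve^4$ for $l\ge r$, which gives the bound on $\sB K^i$.

Let $\nabla v=(a_jv)_j$. By \eqref{eq:E}, it remains to estimate $Q\nabla K^i$. We have
\[
\nabla K^i=K^i\nabla-\sum_{l+l'=i-1}K^lM\sB^*K^{l'} .
\]
The first term and the terms with $l\ge r$ are covered by the bound on $QK^l$. If $l<r$, then $l'\ge r$. We apply Lemma \ref{l:escape} first to $W$ with $l$ steps, and then to $\sB M^*W_lM\sB^*$ with $l'$ steps. The latter matrix has Hilbert--Schmidt norm at most $C\La^2\ve^{10}\sqrt d$. So each of these terms also contributes at most $\ve^4$.
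\end{proof}

\subsection{Products of resolvents}
On $\HH^{\otimes k}$, $k\le4$, an index $l$ means that an operator acts on the $l$-th factor, with a spectral parameter $\om_l'$ in $\CC$ or its conjugate. For the pair $e=\{1,2\}$, and similarly for the other pairs, set
\[
\MM=M_1M_2,\qquad\rho=\alpha d^{-1}\Tr T^2M(\om_1)M(\om_2),\qquad C_e=\frac{\alpha\,\MM\Pi\MM}{1-\rho}\,.
\]
Then $\alpha\Pi\MM\Pi=\rho\Pi$. By the resolvent identity and \eqref{eq:exp},
\[
1-\rho=1-\eta\frac{s(\om_1)-s(\om_2)}{\om_1-\om_2}+O(\ve^{10})=\frac{\om_1'-\om_2'}{\om_1-\om_2}+O(\ve^{10}).
\]
If the two parameters lie in the same half-plane, then $|1-\rho|\ge1/2$ by (R0). If $\Im\om_1>0>\Im\om_2$, the definition of $\CC$ gives
\begin{equation}\label{eq:rho}
\theta\eta+|\om_1-z|+|\om_2-\bar z|\le C\eta|1-\rho| .
\end{equation}

\begin{lemma}\label{l:prod}
We have $\wt R_l\Pi\approx\Pi\approx\Pi R_l$ for $l=1,2$, and
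\begin{equation}\label{eq:pair}
\GG_1\GG_2\approx R_1R_2(\MM+C_{\{1,2\}})\wt R_1\wt R_2 .
\end{equation}
Moreover, summing over all sets $\mathcal P$ of disjoint pairs in $\{1,\dots,k\}$,
\begin{equation}\label{eq:wick}
\E\,\GG_1\cdots\GG_k=\sum_{\mathcal P}\prod_{e\in\mathcal P}C_e\prod_{l\ \mathrm{unpaired}}M_l+O(\theta^{-C}\ve).
\end{equation}
If $x\in\HH^{\otimes k}$ is deterministic and $\Pi_ex=0$ for all pairs $e$, then with high probability
\begin{equation}\label{eq:traceless}
\|S^{\otimes k}x\|_2\le\La^C\|x\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
The commutator $[\wt K_1,K_2]$ is the matrix $\Upsilon=M_2\Phi M_1$. We have
\[
\Upsilon K_2=-\sum_{i,j}a_j^*\,B_iM(\om_1)\otimes M(\om_2)Q_{ji}(\om_2)\approx0,
\]
by \eqref{eq:ccr} and (R2). In the same way $\wt K_1\Upsilon$, $\wt K_l\Phi$ and $\Phi K_l$ are $\approx0$. With \eqref{eq:exp}, the last two relations give the first claim. Furthermore,
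\[
(1-K_2)(1-\wt K_1)=(1-\wt K_1)(1-K_2)-\Upsilon\approx(1-\wt K_1)(1-\alpha M_2\Pi M_1)(1-K_2).
\]
Inverting both sides, we obtain
\[
\wt R_1R_2\approx R_2(1+I_{12})\wt R_1,\qquad I_{12}=\alpha(1-\rho)^{-1}M_2\Pi M_1 .
\]
This gives \eqref{eq:pair}. For more factors, we move all the $\wt R_l$ to the right, beginning with the largest $l$. Here $I_{ll'}$ commutes with the operators on the other factors. The $\wt R_l$ and the $R_l^*$ fix constant vectors. Thus, up to $O(\theta^{-C}\ve)$, the expectation equals the ordered product $\prod_l\big(M_l\prod_{l'>l}(1+I_{ll'})\big)$. Expand this product. Since $k\le4$, a term whose pairs are not disjoint contains two consecutive pairs with one common factor. By \eqref{eq:overlap}, it is $O(\theta^{-C}/d)$. The remaining terms give \eqref{eq:wick}.

Since $M(z)M(\bar z)=1$, \eqref{eq:rho} shows that $\|(1-\Pi)\MM\Pi\|\le C|1-\rho|$. Hence $\|(1-\Pi_e)C_e(1-\Pi_e)\|\le C$. By \eqref{eq:wick} and Gaussian concentration, $|\langle x,\GG_1\cdots\GG_kx\rangle|\le C\|x\|_2^2$ with high probability, and the same holds if some resolvents are omitted. Now \eqref{eq:traceless} follows from \eqref{eq:W}.
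\end{proof}

\subsection{Bounds on $\Psi'$ and on $\|Y'\|_2$}

\begin{lemma}\label{l:Psi}
With high probability, $\|\Psi'\|\le\La^C\theta\ve^{20}$.
\end{lemma}

\begin{proof}
Let $W=\ve^{-20}|\Psi|+\Pi$, so that $\|W\|\le1$. The partial trace of $\Phi^2$ over either factor is at most $d\nu_0\Phi(1)$, and $\Psi-\Phi$ has bounded rank and norm. By (R4), $[W]\le\ve^{20}$ with respect to either factor. Since $K_1$ and $K_2$ commute, Lemma \ref{l:escape} shows that $W^{1/2}K_1^iK_2^{i'}\approx0$ unless $i,i'<r$. Hence $\|W^{1/2}R_1R_2\|_{(n)}\le\La^C$.

Write $\GG_{12}=\GG_1\GG_2$. By Lemma \ref{l:prod}, $\GG_{12}\Pi\approx(1-\rho)^{-1}R_1R_2\MM\Pi$, and therefore
\[
\GG_{12}-\alpha(1-\rho)\GG_{12}\Pi\GG_{12}\approx R_1R_2\MM\wt R_1\wt R_2 .
\]
Let $\mathcal B$ be the image of the unit ball under $W^{1/2}$; it contains the unit ball of the range of $\Pi$. By Lemma \ref{l:transfer}, with high probability all $x,x'\in\mathcal B$ satisfy
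\begin{gather}
|\langle x',\GG_lx\rangle|\le\La^C,\qquad|\langle x',\GG_{12}x\rangle|\le\La^C/|1-\rho|,\label{eq:B1}\\
|\langle x,\GG_{12}x\rangle|\le\La^C+C\|\Pi\GG_{12}x\|_2\|\Pi\GG_{12}^*x\|_2 .\label{eq:B2}
\end{gather}

Let $\GG_*=\GG(z')\otimes\GG(\bar z')$. We have $\Pi\GG_*\Pi=(\theta d)^{-1}\Im\Tr(T\GG(z'))\,\Pi$. By \eqref{eq:wick} with $k=1$ and concentration, the scalar here is at least $1/(2\theta)$. Given $x\in\mathcal B$, we can thus subtract an element of the range of $\Pi$ to obtain $\tilde x$ with $\Pi\GG_*\tilde x=0$. By \eqref{eq:B1}, $\tilde x\in\La^C\mathcal B$.

Put $\phi(\om')=(d^{-1/2}\Tr u^\tp\GG(\om')\tilde x)_u$. By the resolvent identity,
\[
\|\Pi\GG_{12}\tilde x\|_2=\eta\,\frac{|\phi(\om_1')-\phi(\om_2')|}{|\om_1'-\om_2'|}\,.
\]
By \eqref{eq:B1}, this quotient is at most $\La^C$ within each half-plane. By construction, $\phi(z')=\phi(\bar z')$. So the quotient is at most $\La^C$ for all pairs of points $E'\pm iy$ occurring in \eqref{eq:W}. Now \eqref{eq:W}, \eqref{eq:B1} and \eqref{eq:B2} give $\|S^{\otimes2}\tilde x\|_2\le\La^C$.

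Finally, $S^{\otimes2}$ maps the range of $\Pi$ onto that of $\Pi'$. Therefore $\|(1-\Pi')S^{\otimes2}W^{1/2}\|\le\La^C$, and $\Psi'=\theta(1-\Pi')S^{\otimes2}\Psi(S^\tp)^{\otimes2}(1-\Pi')$. The claim follows.
\end{proof}

\begin{lemma}\label{l:coarse}
With high probability, $(H',z',A)$ is $(\La^C,\ve^{1/2})$-regular, and
\begin{gather*}
|s'(\om')-s(\om)|+d^{-1}|\Tr T(\GG-M)|\le\theta^{-C}\ve,\qquad\|(1-\Pi)F_Y\|_2\le2\ve^{10}\sqrt d,\\
\|Y'\|_2\le\La^C\theta^{1/2}\ve^{10}\sqrt{d'},\qquad\mu'\le\La^C\mu .
\end{gather*}
\end{lemma}

\begin{proof}
The bound on $\Tr T(\GG-M)$ follows from \eqref{eq:wick} with $k=1$, (R1) and concentration. In particular, $d'=\theta\Im\Tr T\GG(z')=\theta d(1+O(\theta^{-C}\ve))$. By Lemma \ref{l:fact} and \eqref{eq:small}, $F_Q\approx Q$ and $F_Y\approx Y$. Hence $\|F_Q\|+\|F_Y\|\le\theta^{-C}\ve$ with high probability.

With \eqref{eq:W} and \eqref{eq:new}, we deduce that $\Phi'(1)\le\La^C(T'+\theta^{-C}\ve)$ and $\Tr T'=\theta\Tr T\WW\le\La^Cd'$. Thus $\Pi'$ has norm at most $\La^C$ as a map for the operator norm. This gives the bound on $s'$, and (R0) and (R2) for the new triple. Since the old triple is centered, \eqref{eq:traceless} applies to each $B_j$ and gives $\Tr\Phi'(1)\le\La^Cd'$. Condition (R4) follows from $\nu_0'\le\theta^{-C}\nu_0$. Since $S^{\otimes4}\mathcal N=\mathcal N'$, the bound on $\mu'$ follows from \eqref{eq:traceless} for the component of $\Delta$ orthogonal to $\mathcal N$.

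It remains to consider
\[
(1-\Pi)F_Y=Y+\Psi(\GG-M)+(1-\Pi)\Phi\Pi(\GG-M).
\]
We have $\GG-M=-M(X+sT)\GG$, and $\|X\|_2\le\La^C\sqrt d$ with high probability. So $\|\GG-M\|_2\le\theta^{-C}\sqrt d$, while $\|\Pi(\GG-M)\|_2\le\theta^{-C}\ve\sqrt d$. By (R3) and \eqref{eq:exp}, the last two terms have Hilbert--Schmidt norm at most $\theta^{-C}\ve^{11}\sqrt d$. By \eqref{eq:traceless}, $\|Y^\sharp\|_2\le\La^C\theta\ve^{10}\sqrt d$. Since $Y'=(1-\Pi')((1-\Pi)F_Y)^\sharp$, we obtain the bound on $\|Y'\|_2$. With Lemma \ref{l:Psi}, it gives (R3).
\end{proof}

\subsection{Bounds on $\|Q'\|$ and $\|Y'\|$}
So far we have lost a factor $\theta^{-C}$ in (R2). To turn the loss into a gain, we show that $F_Q$ and $F_Y$ hardly depend on the finest part of $g$, and then apply \eqref{eq:wegner} to that part. Let $\vartheta=\theta^{1/2}$, and write $g=\sqrt{1-\vartheta}\,g'+\sqrt\vartheta\,g''$ with independent standard Gaussian vectors $g',g''$.

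\begin{lemma}\label{l:stable}
Let $F=F_Q$ or $F=F_Y$. With high probability,
\[
\|F(g')\|\le\La^C\theta^{-1/50}\ve,\qquad\|F(g)-F(g')\|\le\La^C\theta^{11/50}\ve .
\]
\end{lemma}

\begin{proof}
Apart from the term $sT$, the function $F$ is a product of the row $\sB$, the resolvent $\GG$ and the column $\sB^*$. Replace $\GG$ by $R(M+M\wt R\EE RM)\wt R$. Each $R$ now stands to the right of $\sB$ or $\EE$, and each $\wt R$ to the left of $\sB^*$ or $\EE$. By Lemma \ref{l:short}, we may cut the four series at $i=2r$. We obtain a polynomial $F_0$ of degree $O(r)$ in the operators $a_j,a_j^*$. By Lemma \ref{l:fact} and \eqref{eq:small},
\begin{equation}\label{eq:F0}
\|F-F_0\|_{(n)}\le\ve^{3/2},\qquad\|F_0\|_{(n)}\le\La^C(n+1)\ve .
\end{equation}
The same bounds hold for the adjoints, since $F$ is close to a polynomial.

Let $g_\varphi=g'\cos\varphi+g''\sin\varphi$. Rotations act unitarily on functions of $(g',g'')$ and preserve degrees. Conjugating $F_0$ with the rotation by $\varphi$ gives a trigonometric polynomial in $\varphi$ of degree $O(r)$. Put $\varphi_0=\theta^{1/100}$. By \eqref{eq:marchaud}, its differences of order $1000$, with step at most $\varphi_0$, have norm $\|\cdot\|_{(\theta^{-4})}$ at most $\La^C\theta^6\ve$. By \eqref{eq:F0} and Lemma \ref{l:transfer}, the same differences of $\varphi\mapsto F(g_\varphi)$ have norm $\|\cdot\|_*$ at most $\theta\ve$. With $f=\|F\|_*$, Marchaud's inequality gives
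\begin{equation}\label{eq:noise}
\|F(g_\varphi)-F(g')\|_*\le C\theta\ve+Cf\varphi/\varphi_0\qquad(0\le\varphi\le\varphi_0).
\end{equation}

It remains to show that $f\le\La^C\theta^{-1/50}\ve$; the second claim then follows by taking $\sin^2\varphi=\vartheta$. We may assume that $f\ge\ve$. By Gaussian concentration, $\|F(g)\|=f+O(\ve^4)$ with high probability. Let $\hat F$ be the hermitian dilation of $F$, and consider the unit Hilbert--Schmidt vector
\[
v=e^{L^2\hat F/f}\big/\|e^{L^2\hat F/f}\|_2 .
\]
Since the dimension is at most $D^C$, we have $\langle v,\hat Fv\rangle\ge\|F\|-Cf/L$. Take $\varphi=\varphi_0/L^3$. By Duhamel's formula and \eqref{eq:noise},
\[
\E\|v(g_\varphi)-v(g')\|_2^2\le4L^4f^{-2}\,\E\|F(g_\varphi)-F(g')\|^2\le CL^{-2}.
\]
The left side equals $2\sum_i(1-\cos^i\varphi)\|v_i\|^2$, where $v_i$ is the Hermite component of $v$ of degree $i$. So the part of $v$ of degree above $n=\varphi^{-2}$ has norm $O(1/L)$. Therefore
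\[
(1-o(1))f\le\E\langle v,\hat Fv\rangle\le\|\hat F\|_{(n)}+o(f).
\]
By \eqref{eq:F0}, $\|\hat F\|_{(n)}\le\La^C\theta^{-1/50}\ve$.
\end{proof}

\begin{lemma}\label{l:op}
With high probability, $\|Q'\|+\|Y'\|\le\theta^{1/5}\ve$.
\end{lemma}

\begin{proof}
Let $Z=F_Q(g')$ or $Z=(1-\Pi)F_Y(g')$. By \eqref{eq:new} and Lemma \ref{l:stable}, it suffices to show that $\|Z^\sharp\|\le\theta^{1/4}\ve$. We know that $\|Z\|\le\La^C\theta^{-1/50}\ve$. We also have $[Z]\le\ve^9$. In the second case this is part of Lemma \ref{l:coarse}. In the first case it follows from (R4): for a unit vector $\xi$,
\[
\sum_j\Big\|\sum_i\xi_iB_i\GG B_j\Big\|_2^2\le\theta^{-C}\nu_0d ,
\]
and similarly for the adjoint.

We now perform the step in two parts. First let
\[
H_1=H+\sqrt{(1-\vartheta)\eta}\sum_jg_j'A_j,\qquad z_1=z-(1-\vartheta)\eta s(z).
\]
This is a step for the directions $\sqrt{1-\vartheta}A_j$, with ratio $\Im z_1/\eta\simeq\vartheta$. By Lemma \ref{l:coarse}, $(H_1,z_1,A)$ is $(\La^C,2\ve^{1/2})$-regular, and its self-energy at $z_1$ is $s(z)+O(\theta^{-C}\ve)$. By Lemma \ref{l:W}, the image $Z_1$ of $Z$ under the map $\sharp$ of this step satisfies $\|Z_1\|\le\La^C\|Z\|$ and $[Z_1]\le\theta^{-C}[Z]$.

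Adding $\sqrt{\vartheta\eta}\sum_jg_j''A_j$ to $H_1$ is a second step with ratio $\simeq\vartheta$. It leads to $H'$ and to a point $z'+O(\theta^{-C}\ve\eta)$, whose weight is comparable to $U'$. If $C_0$ is large, the parameters of both steps satisfy the assumptions under which the preceding lemmas were proved. The bound \eqref{eq:wegner} does not use centering, and $Z_1$ is independent of $g''$. Applying it in the second step, we get
\[
\|Z^\sharp\|\le\La^C\theta^{1/2}\|Z\|+\theta^{-C}\ve^9\le\theta^{1/4}\ve .\qedhere
\]
\end{proof}

\subsection{Bound on $\nu'$ and conclusion}
The holomorphic function $\mathbf b$ vanishes at $(z,\bar z)$. By the Schwarz lemma and \eqref{eq:rho}, for all pairs of parameters,
\begin{equation}\label{eq:schwarz}
|\mathbf b(\om_1,\om_2)|\le Cb\,|1-\rho| .
\end{equation}
The components of the new vector $\mathbf b'$ are $\theta^{3/2}d'^{-1}\Tr B_j\GG(\om_1')T\GG(\om_2')$. By \eqref{eq:wick},
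\[
\E\,\GG(\om_1')T\GG(\om_2')=(1-\rho)^{-1}M(\om_1)TM(\om_2),
\]
up to an error $\theta^{-C}\ve\sqrt d$ in Hilbert--Schmidt norm. Hence $|\E\mathbf b'|\le C\sqrt{\theta\nu_0}$, by \eqref{eq:schwarz} and \eqref{eq:gram}. The differential of $\mathbf b'$ in $g$ is a matrix of the form $(d^{-1}\langle B_j,\mathcal ZB_k\rangle)_{jk}$ with $\|\mathcal Z\|\le\theta^{-C}$. Its Hilbert--Schmidt norm is at most $\theta^{-C}\nu_0$. The Poincar\'e inequality, concentration and (R4) give
\begin{equation}\label{eq:b}
b'\le C\sqrt{\theta\nu_0}
\end{equation}
with high probability.

For $l=1,2$, let $(W_l,W_l')$ be either $(\Im M(\om_l),\Im\GG(\om_l'))$ or $(1,1)$. We apply \eqref{eq:wick} and concentration to
\[
d^2\|V(W_1',W_2')\|_2^2=\langle\Delta,(W_1'\otimes W_2'\otimes W_1'\otimes W_2')\Delta\rangle .
\]
The terms without pairs give $d^2\|V(W_1,W_2)\|_2^2$. For $e=\{1,2\}$ or $\{3,4\}$, we have $\|\Pi_e\MM\Delta\|_2\le Cd\sqrt{\nu_0}\,b|1-\rho|$ by \eqref{eq:schwarz}. If both of these pairs are contracted, we get the bound $Cdb^2$ times both factors $|1-\rho|$. So the terms involving these pairs contribute at most $Cd^2\nu_0b^2$. For the other pairs, $\|\Pi_e\MM\Delta\|_2\le C\|\Phi\|\le C$, and they contribute at most $C\theta^{-2}$. Altogether,
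\[
\|V(W_1',W_2')\|_2\le\|V(W_1,W_2)\|_2+C\big(b\sqrt{\nu_0}+\theta\nu_0+1/d'\big).
\]

We have $V'(Z_1,Z_2)=(\theta d/d')V(S^\tp Z_1S,S^\tp Z_2S)$. Here $S^\tp(\Im M')S=\Im\GG$, and $S^\tp S$ is bounded by \eqref{eq:W}. We conclude that, for $k=0,1,2$,
\begin{equation}\label{eq:nuk}
\nu_k'\le(1+C/\La)\nu_k+\La^C\Big(\sum_{l>k}\nu_l+b\sqrt{\nu_0}+\theta^{1/2}\nu_0+1/d'\Big).
\end{equation}

Finally we center the new triple. This multiplies $b'$ by at most a constant and changes $\nu_k'$ by at most $Cb'\sqrt{\nu_0'}$. So \eqref{eq:b} and \eqref{eq:nuk} remain valid. Choose $C_1$ one larger than the exponent in \eqref{eq:nuk}. We add the inequalities with the weights in the definition of $\nu$, and use
\[
\La^{3C_1}b\sqrt{\nu_0}\le\La^{-1}(\nu_0+\La^{10C_1}b^2).
\]
This proves \eqref{eq:nustep}. By Lemma \ref{l:stab} and \eqref{eq:b}, centering changes the quantities in (R2) and (R3), and $s'$, by at most $\La^C\ve^{50}$. The remaining claims of Lemma \ref{l:step} now follow from Lemmas \ref{l:Psi}, \ref{l:coarse} and \ref{l:op}, since $\Tr T\GG=\beta D\eta\,m'(\om')$ and $|\om-z|\le\theta\eta$ for $\om'\in\DD'$. \qed

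\section{Universality of the local statistics}\label{s:univ}

We use the following special case of \cite[Theorem 1.9]{BH}. Let $\beta>0$ be rational. Let $s_D(w)=r_D+\sum_a(x_a-w)^{-1}$, where $r_D$ is real and $\{x_a\}$ is a random configuration of $D$ real points. Suppose that, for every $n$ and uniformly on compact subsets of $\mathbb C\setminus\mathbb R$,
\begin{multline*}
\E\Big[\Big(\frac{2-\beta}\beta\partial_ws_D(w)+s_D(w)^2+1\Big)\prod_{l=1}^ns_D(w_l)\\
+\frac2\beta\sum_{l=1}^n\partial_{w_l}\Big(\frac{s_D(w)-s_D(w_l)}{w-w_l}\Big)\prod_{l'\ne l}s_D(w_{l'})\Big]\longrightarrow0 .
\end{multline*}
Then $\{x_a/\pi\}$ converges in law to $\mathrm{Sine}_\beta$.

\begin{proof}[Proof of Theorem \ref{t:sine}]
Let $\varrho=\pi\rho_{sc}(E)$ and
\[
s_D(w)=\varrho^{-1}\Big(m\Big(\hat E+\frac w{D\varrho}\Big)+\frac E2\Big).
\]
This function has the required form, with $x_a=D\varrho(\la_a-\hat E)$, and $P=\varrho^2(s_D^2+1)$. Take $\Theta=\prod_ls_D(w_l)$ in Lemma \ref{l:loop}. The expectation on the left of \eqref{eq:loop} is then $\varrho^2$ times the expectation above. By Theorem \ref{t:law} and the resolvent identity, all moments of $s_D$ are bounded on compact subsets of $\mathbb C\setminus\mathbb R$, and so are the moments of $\Xi/L$. The right side of \eqref{eq:loop} is therefore $O(L^2\theta^{1/4})$, which tends to zero.
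\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spacing}]
Let $\phi$ and $h$ be continuous and compactly supported, with $h\ge0$ and $\int h=1$. With $x_a=D\rho_{sc}(E)(\la_a-E)$, put
\[
F_\ell(E)=\frac1\ell\sum_ah(x_a/\ell)\,\phi(x_{a+1}-x_a).
\]
This functional is continuous at simple configurations. By Theorem \ref{t:law}, $F_\ell(\hat E)$ has bounded moments, locally uniformly in $E\in(-2,2)$. By Theorem \ref{t:sine}, $\E|F_\ell(\hat E)-\int\phi\,dp_\beta|$ converges, as $D\to\infty$, to the corresponding quantity for $\mathrm{Sine}_\beta$. For $\beta=1,2,4$ this process is ergodic, since its correlation functions factorize at large distances \cite{Me}. So the limit tends to zero as $\ell\to\infty$.

Let $\psi$ be continuous with compact support in $(-2,2)$. Integration over $E$ absorbs the shift $\hat E-E$. By dominated convergence,
\[
\lim_{\ell\to\infty}\limsup_{D\to\infty}\E\int\Big|F_\ell(E)-\int\phi\,dp_\beta\Big|\,|\psi(E)|\rho_{sc}(E)\,dE=0 .
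\]
On the other hand, for fixed $\ell$, uniform continuity gives
\[
\int F_\ell\,\psi\rho_{sc}\,dE=\frac1D\sum_a\psi(\la_a)\,\phi\big(D\rho_{sc}(\la_a)(\la_{a+1}-\la_a)\big)+o(1).
\]
Hence the sum on the right converges in probability to $\int\psi\rho_{sc}\int\phi\,dp_\beta$. By Theorem \ref{t:law}, also $D^{-1}\sum_a\psi(\la_a)\to\int\psi\rho_{sc}$. Letting $\psi$ increase to $1$ on $(-2,2)$, we obtain vague convergence of the spacing distribution. Since $p_\beta$ is a probability measure, the convergence is weak.
\end{proof}

\appendix

\section{Standard inequalities}\label{s:app}

For hermitian $n\times n$ matrices $B_j$, the matrix Khintchine inequality states that
\[
\E\Big\|\sum_jg_jB_j\Big\|\le\Big(2\log(2n)\Big\|\sum_jB_j^2\Big\|\Big)^{1/2}.
\]
Let $Z_i$ be independent centered hermitian $n\times n$ matrices with $\|Z_i\|\le a$ and $\|\sum_i\E Z_i^2\|\le v$. The matrix Bernstein inequality states that
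\[
\P\Big(\Big\|\sum_iZ_i\Big\|\ge C(\sqrt{vx}+ax)\Big)\le2ne^{-x}.
\]
Both are proved in \cite{Tr1}, and they extend to non-hermitian matrices by dilation. Freedman's inequality \cite{Fr} is the same bound for scalar martingale differences whose conditional variances have sum at most $v$.

For a standard Gaussian vector, a real $1$-Lipschitz function deviates from its mean by more than $x$ with probability at most $2e^{-x^2/2}$. The Poincar\'e inequality reads $\operatorname{Var}f\le\E|\nabla f|^2$. Hypercontractivity gives $\|v\|_{L^4}\le3^{n/2}\|v\|_{L^2}$ for polynomials $v$ of degree $n$ with values in a Hilbert space. See \cite{Bo}.

Finally, let $f$ be a bounded continuous function on $\mathbb R$ with values in a Banach space. Let $\om_k(t)$ be the supremum of the norms of its differences of order $k$ with step at most $t$. Then
\begin{equation}\label{eq:marchaud}
\begin{aligned}
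\om_k(t)&\le(rt)^k\sup\|f\|&&\text{if $f$ is a trigonometric polynomial of degree $r$,}\\
\om_1(t)&\le C_k\big(\om_k(t_0)+(t/t_0)\sup\|f\|\big)&&\text{for $t\le t_0$.}
\end{aligned}
\end{equation}
These follow from the inequalities of Bernstein and Marchaud \cite[Chapters 2 and 4]{DL}, applied to linear functionals of $f$.

\begin{thebibliography}{99}

\bibitem{AR} N. Alon, Y. Roichman, Random Cayley graphs and expanders. \emph{Random Structures Algorithms} 5 (1994), 271--284.

\bibitem{BBH} A. S. Bandeira, M. T. Boedihardjo, R. van Handel, Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234 (2023), 419--487.

\bibitem{BKNPW} A. S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti, R. Wang, Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982.

\bibitem{BKM} A. Basu, P. K. Kothari, S. Midha, Sharp bounds on ground state energy of the SYK model. arXiv:2607.27185.

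\bibitem{BC} L. Benigni, G. Cipolloni, Local law and delocalization for the Sachdev--Ye--Kitaev model. arXiv:2608.03771.

\bibitem{Bo} V. I. Bogachev, \emph{Gaussian Measures}. American Mathematical Society, 1998.

\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix statistics. arXiv:2607.07617.

\bibitem{BMP} P. Bourgade, K. Mody, M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} 390 (2022), 1017--1079.

\bibitem{BvH} T. Brailovskaya, R. van Handel, Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34 (2024), 1734--1838.

\bibitem{CMS} C. Cacciapuoti, A. Maltsev, B. Schlein, Bounds for the Stieltjes transform and the density of states of Wigner matrices. \emph{Probab. Theory Related Fields} 163 (2015), 1--59.

\bibitem{DL} R. A. DeVore, G. G. Lorentz, \emph{Constructive Approximation}. Springer, 1993.

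\bibitem{Dy} F. J. Dyson, The threefold way. Algebraic structure of symmetry groups and ensembles in quantum mechanics. \emph{J. Math. Phys.} 3 (1962), 1199--1215.

\bibitem{ESY} L. Erd\H os, B. Schlein, H.-T. Yau, Wegner estimate and level repulsion for Wigner random matrices. \emph{Int. Math. Res. Not.} (2010), 436--479.

\bibitem{EYY} L. Erd\H os, H.-T. Yau, J. Yin, Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229 (2012), 1435--1515.

\bibitem{Fr} D. A. Freedman, On tail probabilities for martingales. \emph{Ann. Probab.} 3 (1975), 100--118.

\bibitem{GJS} A. Gamburd, D. Jakobson, P. Sarnak, Spectra of elements in the group ring of $SU(2)$. \emph{J. Eur. Math. Soc.} 1 (1999), 51--85.

\bibitem{HHW} Y. He, J. Huang, X. Wang, Bulk universality of random regular graphs. arXiv:2610.08127.

\bibitem{LR} J. D. Lafferty, D. N. Rockmore, Level spacings for Cayley graphs. In \emph{Emerging Applications of Number Theory}, IMA Vol. Math. Appl. 109, Springer, 1999.

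\bibitem{LaRu} Z. Landau, A. Russell, Random Cayley graphs are expanders: a simple proof of the Alon--Roichman theorem. \emph{Electron. J. Combin.} 11 (2004), R62.

\bibitem{Me} M. L. Mehta, \emph{Random Matrices}, third edition. Elsevier, 2004.

\bibitem{OAI} OpenAI, GOE bulk universality for fixed-degree random regular graphs. Preprint, 2026, \url{github.com/openai/math}.

\bibitem{vSW} P. von Soosten, S. Warzel, Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} 24 (2019), no. 75.

\bibitem{Tr1} J. A. Tropp, An introduction to matrix concentration inequalities. \emph{Found. Trends Mach. Learn.} 8 (2015), 1--230.

\bibitem{Tr2} J. A. Tropp, Second-order matrix concentration inequalities. \emph{Appl. Comput. Harmon. Anal.} 44 (2018), 700--736.

\bibitem{YY} F. Yang, J. Yin, Delocalization and bulk universality for finite-volume Anderson models at weak disorder. arXiv:2612.36895.

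\end{thebibliography}

\end{document}
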